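\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Def}{Definition}[section]
\newtheorem{Lemma}[Def]{Lemma}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Theorem}[Def]{Theorem}
\newtheorem{Prop}[Def]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\jp}[1]{\langle #1\rangle}

\title{$L^p$ estimates for wave equations with Grushin type coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
At a fixed time, Euclidean waves lose $(d-1)|\frac1p-\frac12|$ derivatives in $L^p(\R^d)$. We find the critical loss for the degenerate operators $\cL=-\Delta_x-(x_1^{2m}+\dots+x_{d_1}^{2m})\Delta_y$ on $\R^{d_1}\times\R^{d_2}=\R^d$, for all $1\le p\le\infty$. If $m=1$ or $d_1\geq2$, it is the Euclidean one. For the Grushin operator ($m=1$) this was known only in the plane, for data supported in a strip. If $d_1=1$ and $m\ge2$, the Euclidean estimate fails, and the critical loss is $(d-\frac23)|\frac1p-\frac12|$. The proof adapts a method of Frey and Portal, in which the Phillips calculus of a commutative group replaces the Fourier transform. Our group is generated by the number operators of anharmonic oscillators, and its periodicity controls waves that oscillate many times across the degenerate set.
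\end{abstract}

\maketitle

\section{Introduction}

The fixed time $L^p$ theory of the wave equation goes back to Peral \cite{Peral} and Miyachi \cite{Miyachi}, who showed that the loss of derivatives on $\R^d$ is exactly $(d-1)|\frac1p-\frac12|$. Seeger, Sogge and Stein \cite{SSS} obtained the same bound for smooth elliptic operators. For a sub-Laplacian on a manifold of dimension $d$, the loss is never smaller \cite{MMN}. Matching upper bounds were proved for Heisenberg groups by M\"uller and Stein \cite{MSt}, for groups of Heisenberg type by M\"uller and Seeger \cite{MSe}, and for M\'etivier groups by Martini and M\"uller \cite{MM2}.

Much less is known for the Grushin operator $G=-\Delta_x-|x|^2\Delta_y$ on $\R^{d_1}\times\R^{d_2}$, whose rank drops at $x=0$. Whether the Euclidean exponent is correct for $G$ is the problem taken up in Meyer's thesis \cite{Meyer}. He proved it when $d_1=d_2=1$ and the data are supported in a fixed strip $|x|\le C$. For $d_2=1$, Jotsaroop and Thangavelu \cite{JT} bounded $\sin(t\sqrt G)/\sqrt G$ on $L^p$ for $|\frac1p-\frac12|<\frac1{d_1+2}$. To our knowledge, the best bound for general data is a loss of $(d_1+d_2)|\frac1p-\frac12|+\epsilon$, which follows from the sharp multiplier theorems of \cite{MSi,MM1}. For Grushin operators of higher step, we know only of the bounds implied by the multiplier theorems of Dall'Ara and Martini \cite{DM1,DM2}.

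We solve this problem, and its higher step analogue, for the operators
$$
\cL=-\Delta_x-V(x)\Delta_y,\qquad V(x)=\sum_{j=1}^{d_1}x_j^{2m},\qquad (x,y)\in\R^{d_1}\times\R^{d_2},
$$
where $m,d_1,d_2$ are positive integers. Put $d=d_1+d_2$ and
\begin{equation}\label{eq:sp}
s_p=d_*\Big|\frac1p-\frac12\Big|,\qquad
d_*=\begin{cases}d-1&\text{if $m=1$ or $d_1\ge2$},\\ d-\frac23&\text{if $d_1=1$ and $m\ge2$}.\end{cases}
\end{equation}
For $1\le p\le\infty$, we prove that \emph{$(I+t^2\cL)^{-\alpha/2}\exp(it\sqrt\cL)$ is bounded on $L^p(\R^d)$, uniformly in $t$, if $\alpha>s_p$, and is unbounded for every $t\ne0$ if $\alpha<s_p$} (Theorems \ref{thm:main} and \ref{thm:lower}). The case $m=1$ is the Grushin operator in all dimensions. The second line of \eqref{eq:sp} shows that the Euclidean estimate already fails for $-\partial_x^2-x^4\partial_y^2$, although this operator satisfies a multiplier theorem with the Euclidean threshold \cite{DM2}. For $d_1\ge2$ we also obtain the sharp $L^1$ bound for compactly supported multipliers, without the restriction $d_1\ge md_2$ of \cite{DM1} (Corollary \ref{cor:mult}).

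The method comes from the work of Frey and Portal \cite{FP} on elliptic operators with structured Lipschitz coefficients. They write their operator in terms of commuting generators of bounded groups, and use the Phillips calculus of these groups in place of Fourier multipliers. They then cut the joint spectrum into parabolic sectors. On each sector, the wave group is an element of the commutative group times a bounded multiplier. Their construction builds on the Hardy spaces for Fourier integral operators of \cite{Smith,HPR}.

For $\cL$, the natural commuting generators are $|D_y|$ and the number operators of the oscillators $-\partial_{x_j}^2+x_j^{2m}|D_y|^2$. Their groups are not bounded on $L^p$. However, the number operators generate periodic groups, so that a bound on wave packets for bounded times holds for all times. This matters because, at frequency $\lambda$ and quantum number $n$, a wave oscillates about $\lambda/n$ times in unit time. The use of such periodic groups in spectral asymptotics goes back to \cite{CdV1,HR}. The new exponent comes from the second term of the Bohr--Sommerfeld rule, which vanishes only for $m=1$. It changes the phase by about $\lambda/n^2$, and at $n=\lambda^{1/3}$ this is enough to spread the wave over the whole region available to it.

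Sections \ref{sec:prelim} and \ref{sec:1d} collect background and the facts needed about a single oscillator. Section \ref{sec:transport} introduces the commutative group, and Section \ref{sec:packets} shows that it acts boundedly on wave packets. Section \ref{sec:spaces} defines norms for which the group is isometric and compares them with $L^1$. The upper bounds are proved in Section \ref{sec:wave}, and the lower bounds in Section \ref{sec:lower}.

We do not decide the endpoint $\alpha=s_p$. The proof also uses the additive structure of $V$, so it does not cover $V=|x|^{2m}$ when both $m\ge2$ and $d_1\ge2$.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\beta=\frac1{m+1}$, $\gamma=\frac m{m+1}$ and $\jp z=(1+|z|^2)^{1/2}$. Fix $\psi\in C_c^\infty((\frac12,2))$ with $\sum_{\lambda\in2^\Z}\psi(\cdot/\lambda)=1$ on $(0,\infty)$, and $\tilde\psi\in C_c^\infty((\frac14,4))$ equal to $1$ on $[\frac12,2]$. Fix also $\chi,\tilde\chi\in C_c^\infty(\R)$ with $\sum_{c\in\Z}\chi(\cdot-c)=1$ and $\tilde\chi=1$ on $\supp\chi$.

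The dilations $(x,y)\mapsto(tx,t^{m+1}y)$ conjugate $\cL$ to a multiple of itself. Hence the $L^p$ operator norm of $F(t\sqrt\cL)$ does not depend on $t>0$.

The next statement combines the doubling property, finite propagation speed and Gaussian bounds of \cite{RS} with the multiplier estimates of \cite{DOS}.

\begin{Theorem}\label{thm:RS}
Let $W\geq 0$ be a smooth function on $\R^{d_1}$ comparable to $|x|^{2m}$, to $\min(1,|x|^{2m})$, or to $1$. Let $\cL_W=-\Delta_x-W(x)\Delta_y$. Then $\cos(t\sqrt{\cL_W})$ propagates with speed at most one in $x$. For even $F\in\mathcal S(\R)$, the quantity $\sup_{t>0}\|F(t\sqrt{\cL_W})\|_{L^1\to L^1}$ is bounded by a Schwartz seminorm of $F$, which depends on $W$ only through the comparability constants.
\end{Theorem}

We write $\Op(a)=a(z,\hbar D)$ for $0<\hbar\le 1$. The following is the semiclassical functional calculus \cite[Chapter 8]{DS}.

\begin{Theorem}\label{thm:fc}
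Let $\mathsf p\ge0$ be a smooth symbol such that $1+\mathsf p$ is an order function and all derivatives of $\mathsf p$ are $O(1+\mathsf p)$. Let $P$ be its Weyl quantisation, and let $f$ range over a bounded subset of $C_c^\infty(\R)$. For small $\hbar$, $f(P)=\Op(a)$ with $a=f(\mathsf p)+\hbar a_1$, where all derivatives of $a_1$ are $O((1+\mathsf p)^{-J})$ for every $J$. Outside the support of $f(\mathsf p)$, they are $O(\hbar^J(1+\mathsf p)^{-J})$.
\end{Theorem}

For $g(r)=\int_\R e^{-i\tau r}\check g(\tau)\,d\tau$, $\rho>0$ and $K\geq0$, set
$$
\|g\|_{A^K_\rho}=\int_\R(1+|\tau|/\rho)^K|\check g(\tau)|\,d\tau .
$$
This is a Banach algebra norm. It reduces our estimates to the case $d_2=1$.

\begin{Lemma}\label{lem:radial}
Let $\lambda\ge1$, $r_0>0$ and $\rho=\lambda/r_0$. If $\supp g\subset[r_0/2,2r_0]$, then
$$
\int_{\R^{d_2}}\jp{y/\rho}^K\Big|\int_{\R^{d_2}}e^{iy\cdot\eta}g(|\eta|)\,d\eta\Big|\,dy\lesssim\lambda^{\frac{d_2-1}2}\|g\|_{A_\rho^{K+d_2}}.
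$$
\end{Lemma}

\begin{proof}
Write $g(|\eta|)=\int\check g(\tau)e^{-i\tau|\eta|}\tilde\psi(|\eta|/r_0)\,d\tau$. By stationary phase on the sphere, the inverse Fourier transform of $e^{-i\tau|\eta|}\tilde\psi(|\eta|/r_0)$ is
$$
O\big(r_0^{d_2}\jp{r_0\tau}^{-\frac{d_2-1}2}\jp{r_0(|y|-|\tau|)}^{-J}\big)
$$
for every $J$. Its weighted $L^1$ norm is therefore $O(\jp{r_0\tau}^{(d_2-1)/2}\jp{\tau/\rho}^K)$. Finally, $\jp{r_0\tau}\le\lambda\jp{\tau/\rho}$.
\end{proof}

\section{The one dimensional case}\label{sec:1d}

Let $E_0<E_1<\cdots$ be the eigenvalues of $-\partial_x^2+x^{2m}$ on $L^2(\R)$. Let $\phi_k$ be the real normalised eigenfunctions; $\phi_k$ is a Schwartz function with the parity of $k$. Put $\mu_k=E_k^{1/(2\gamma)}$. We use the Bohr--Sommerfeld rule to all orders \cite{HR,CdV2}; see also \cite{BOW}.

\begin{Theorem}\label{thm:BS}
There is an asymptotic expansion $k+\frac12\sim\sum_{j\ge0}b_j\mu_k^{1-2j}$ as $k\to\infty$, with
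$$
b_0=\frac1\pi\int_{-1}^1\sqrt{1-x^{2m}}\,dx,\qquad
b_1=-\frac{(m-1)(2m-1)}{24\pi}\int_{-1}^1\frac{x^{2m-2}}{\sqrt{1-x^{2m}}}\,dx .
$$
In particular, $b_1\ne0$ when $m\geq2$.
\end{Theorem}

Invert this expansion, sum it asymptotically, and correct the rapidly decreasing errors at the half integers. This gives a smooth positive increasing function $\mu$ on $(0,\infty)$ such that $\mu(k+\frac12)=\mu_k$ and
\begin{equation}\label{eq:mu}
\mu(\nu)=\frac\nu{b_0}-\frac{b_1}\nu+e(\nu),\qquad |e^{(j)}(\nu)|\lesssim\nu^{-3-j}\quad(\nu\ge\tfrac18,\ j\geq0).
\end{equation}
For $m=1$ we take $\mu(\nu)=2\nu$.

\begin{Lemma}\label{lem:eigen}
(i) For all $E>0$ and $x\in\R$, $\sum_{E_k\le E}\phi_k(x)^2\lesssim E^{1/2}$.

(ii) If $m\ge2$ and $k$ is even, then $\int_{x^{2m}\le E_k/2}\phi_k^2\ge\frac13$ and $\phi_k(0)^2\sim E_k^{-1/(2m)}$. Moreover, $|\phi_k^{(j)}(x)|\lesssim E_k^{j/2-1/(4m)}$ for $x^{2m}\le\frac34E_k$ and $j\geq0$.
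\end{Lemma}

\begin{proof}
Part (i) holds because the heat kernel of the oscillator is dominated by the free one.

For (ii), the virial identity gives $\int x^{2m}\phi_k^2=E_k/(m+1)$. The first claim follows by Chebyshev's inequality. Let $H=\phi_k^2+(\phi_k')^2/(E_k-x^{2m})$. On the interval $x^{2m}\le\frac34E_k$, the eigenvalue equation gives $|H'|\le H\,|(\log(E_k-x^{2m}))'|$. Hence $H\sim H(0)=\phi_k(0)^2$ there. The integral of $H$ over this interval lies between $\frac13$ and $5$, since $\int(\phi_k')^2\le E_k$. This gives the size of $\phi_k(0)$ and the bounds for $j=0,1$. The bounds for higher derivatives follow from the equation.
\end{proof}

\section{The transport groups}\label{sec:transport}

For $r>0$, the operator $h_r=-\partial_x^2+r^2x^{2m}$ has eigenfunctions $\phi_{k,r}(x)=r^{\beta/2}\phi_k(r^\beta x)$ and eigenvalues $r^{2\beta}E_k$.

\begin{Def}
Define $\sN(r)$ by $\sN(r)\phi_{k,r}=(k+\frac12)\phi_{k,r}$. Let $\sN_j$ be the operator on $L^2(\R^d)$ that, after a Fourier transform in $y$, acts as $\sN(|\eta|)$ in the variable $x_j$. Write $\sN=(\sN_1,\dots,\sN_{d_1})$. The transport group is the commutative unitary group
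$$
\exp(i(\theta\cdot\sN-\tau|D_y|)),\qquad(\theta,\tau)\in\R^{d_1}\times\R.
$$
\end{Def}

Its two basic properties are
\begin{equation}\label{eq:period}
\exp(2\pi i\sN_j)=-I
\end{equation}
and
\begin{equation}\label{eq:Lambda}
\sqrt\cL=\Lambda(\sN,|D_y|),\qquad\Lambda(\nu,r)=r^\beta\Big(\sum_{j=1}^{d_1}\mu(\nu_j)^{2\gamma}\Big)^{1/2}.
\end{equation}
A multiplier $M(\nu,r)$ acts on functions $g(x,r)$, for each fixed $r$, through the functional calculus of the operators $\sN(r)$. If $M\in C_c^\infty((0,\infty)^{d_1+1})$, this gives
$$
(M\delta_{x^0})(x,r)=\sum_{k\in\mathbb N_0^{d_1}}M(k_1+\tfrac12,\dots,k_{d_1}+\tfrac12,r)\prod_j\phi_{k_j,r}(x_j)\phi_{k_j,r}(x^0_j).
$$
The kernel of $M(\sN,|D_y|)$ with source $(x^0,0)$ is then
\begin{equation}\label{eq:kernel}
(2\pi)^{-d_2}\int_{\R^{d_2}}e^{iy\cdot\eta}(M\delta_{x^0})(x,|\eta|)\,d\eta .
\end{equation}

In the plane, the number operator is microlocally pseudodifferential. Its symbol is
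$$
q(x,\xi,\eta)=b_0(\xi^2+x^{2m}\eta^2)^{1/(2\gamma)}\eta^{-1/m}\qquad(\eta>0),
$$
which is homogeneous of degree one in $(\xi,\eta)$ because $\frac1\gamma-\frac1m=1$. For $\Theta\in C_c^\infty((0,\infty)^2)$, write $\Theta_\hbar=\Theta(\hbar\sN,\hbar D_y)$, acting on $L^2(\R^2)$.

\begin{Lemma}\label{lem:psido}
For small $\hbar$, $\Theta_\hbar=\Op(a)$ with $a=\Theta(q,\eta)+\hbar a_1$. Here $a_1$ is independent of $y$ and bounded in the Schwartz class of $(x,\xi,\eta)$. Outside any fixed neighbourhood of $\supp\Theta(q,\eta)$, it is $O(\hbar^\infty)$ in that class.
\end{Lemma}

\begin{proof}
We have $\hbar\mu(\sN(r))=(\hbar^2h_r)^{1/(2\gamma)}(\hbar r)^{-1/m}$. By \eqref{eq:mu}, $\hbar\mu(u/\hbar)=u/b_0+O(\hbar^2)$ in $C^\infty_{\rm loc}(0,\infty)$. Inverting this function of $u$ gives $\Theta_\hbar=G_\hbar(P,\hbar D_y)$, where
$$
G_\hbar(E,\eta)=\Theta(b_0E^{1/(2\gamma)}\eta^{-1/m},\eta)+O(\hbar^2)\quad\text{in }C_c^\infty((0,\infty)^2).
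$$
Here $P$ has symbol $\xi^2+x^{2m}\varsigma(\eta)$, with $\varsigma\in C_b^\infty$ bounded below by a positive constant and equal to $\eta^2$ on the relevant interval. Expand $G_\hbar$ in a Fourier series in $\eta$, and apply Theorem \ref{thm:fc} to each term.
\end{proof}

\section{Wave packets}\label{sec:packets}

In this section we work on $\R^{d'}$, with a frequency $\lambda\ge1$ and $\hbar=1/\lambda$. The packets below are those of \cite{SSS,Smith}. We include the proofs in the form that we need.

\begin{Def}
For a unit vector $\omega$, let $B_\omega$ be the linear map that multiplies $\omega$ by $\lambda$ and $\omega^\perp$ by $\lambda^{1/2}$. A wave packet at $(z_0,\omega)$ is a function
$$
\varphi(z)=\det B_\omega\;\Phi(B_\omega(z-z_0)),
$$
where $\Phi$ lies in a bounded subset of $\mathcal S(\R^{d'})$ that is independent of $\lambda$, $z_0$ and $\omega$.

An operator $\Op(a)$ is localised in a closed set $\Sigma\subset\{(z,\zeta):C^{-1}\le|\zeta|\le C\}$ if all derivatives of $a$ are $O(\jp\zeta^{-J})$ for every $J$, and are $O(\hbar^J\jp\zeta^{-J})$ outside $\Sigma$.
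\end{Def}

Packets satisfy $\|\jp{z-z_0}^K\varphi\|_1\lesssim1$ for every $K$. We call a function $f$ negligible if $f(z_0+\cdot)$ is $O(\hbar^\infty)$ in $\mathcal S$. A negligible function is itself a packet.

\begin{Lemma}\label{lem:packets}
(i) If $a$ is bounded in $C_b^\infty$, then $\Op(a)$ maps packets at $(z_0,\omega)$ to packets at $(z_0,\omega)$. So does $\lambda^{1/2}\Op(a)$, if in addition $a$ vanishes on $\{z_0\}\times\R\omega$.

(ii) If $A$ is localised, then $A\delta_{z_0}$ is a sum of $O(\lambda^{(d'-1)/2})$ packets centred at $z_0$.
\end{Lemma}

\begin{proof}
(i) The operator acts on $\Phi$ through the symbol $a(z_0+B_\omega^{-1}Z,\hbar B_\omega\Xi)$. This symbol is bounded in $C_b^\infty$, so it preserves $\mathcal S$. In the second case, Taylor's formula writes $\lambda^{1/2}$ times this symbol as a sum of such symbols multiplied by coordinates of $Z$ and $\Xi$.

(ii) Up to a negligible function, restrict the Fourier integral for $A\delta_{z_0}$ to frequencies of size $\lambda$. Then split it into cones of aperture $\lambda^{-1/2}$. Each piece is $A$ applied to a packet.
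\end{proof}

\begin{Prop}\label{prop:flow}
Let $Q=\Op(q_0+\hbar q_1)$ be self-adjoint, with $q_0$ real and $q_0,q_1$ bounded in $C_b^\infty$. Let $A$ be localised in a set $\Sigma$ that is invariant under the Hamiltonian flow of $q_0$. Suppose that, within a fixed distance of $\Sigma$, $q_0$ agrees with a function that is homogeneous of degree one in $\zeta$ and has bounded derivatives on $|\zeta|=1$.

Then, for $|\theta|\le2\pi$ and every packet $\varphi$ centred at $z_0$, the function $e^{i\theta Q/\hbar}A\varphi$ is a sum of $O(1)$ packets centred at distance $O(1)$ from $z_0$.
\end{Prop}

\begin{proof}
Commuting with $z-z_0$ and $\hbar D$ shows that $e^{i\theta Q/\hbar}$ preserves negligible functions. By Egorov's theorem, we may divide the time interval into finitely many short ones and insert a microlocal cutoff near $\Sigma$ at each step. On a short interval, the geometric optics construction \cite[Chapters 10--11]{Zw} replaces the propagator, up to a negligible error, by
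$$
\Gamma f(z)=\int e^{i\phi(z,\zeta)}a(z,\hbar\zeta)\hat f(\zeta)\,d\zeta .
$$
Here $a$ is bounded in $C_b^\infty$ and supported in $|\hbar\zeta|\sim1$. The phase is homogeneous of degree one, and $\phi-z\cdot\zeta$ is small, with bounded derivatives, on $|\zeta|=1$. It suffices to show that $\Gamma$ maps a packet at $(z_0,\omega)$ to a sum of two packets.

The region $|\zeta\cdot\omega|\le\frac34|\zeta|$ contributes a negligible function. The two cones $\pm\zeta\cdot\omega\ge\frac12|\zeta|$ are treated in the same way, so we take the plus sign. Let $\varkappa(z)=\partial_\zeta\phi(z,\omega)$, a diffeomorphism close to the identity. The function $E(z,\zeta)=\phi(z,\zeta)-\zeta\cdot\varkappa(z)$ is homogeneous and vanishes to second order on the ray $\R_+\omega$. Hence all derivatives of $E(z,B_\omega\Xi)$ in $(z,\Xi)$ are $O(\jp\Xi^2)$ on the support of the amplitude. Absorbing $e^{iE}$ into the amplitude, we find that the contribution of the cone is
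$$
\det B_\omega\;\Psi\big(z,B_\omega(\varkappa(z)-z_0)\big).
$$
Here $\Psi$ and its $z$ derivatives are bounded in the Schwartz class of the second variable.

Let $z_1=\varkappa^{-1}(z_0)$, and let $\omega_1$ be the direction of $d\varkappa(z_1)^T\omega$. Consider
$$
Y(Z)=B_\omega\big(\varkappa(z_1+B_{\omega_1}^{-1}Z)-z_0\big).
$$
Since $d\varkappa(z_1)$ maps $\omega_1^\perp$ onto $\omega^\perp$, the matrix $dY(0)$ is bounded and has a bounded inverse. All higher derivatives of $Y$ are bounded. With $z=z_1+B_{\omega_1}^{-1}Z$, we have $\lambda^{1/2}|z-z_1|\lesssim|Y|$. The nonlinear part of $Y$ is therefore $O(\lambda|z-z_1|^2)=O(|Y|^2)$, and so $|Z|\lesssim\jp Y^2$. Thus the contribution of the cone is a packet at $(z_1,\omega_1)$.
\end{proof}

Periodicity removes the restriction on $\theta$ for the transport group.

\begin{Cor}\label{cor:group}
Let $\Theta\in C_c^\infty((0,\infty)^2)$, let $\hbar$ be small, and let $\varphi$ be a packet on $\R^2$ centred at $(x^0,0)$. For every $K$, uniformly in $x^0$,
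$$
\sup_{\theta\in\R}\big\|\jp x^K\jp y^K\exp(i\theta\sN)\Theta_\hbar\varphi\big\|_{L^1(\R^2)}\lesssim1 .
$$
\end{Cor}

\begin{proof}
By \eqref{eq:period}, we may assume $|\theta|\le2\pi$. Choose a real $\Theta'\in C_c^\infty((0,\infty)^2)$ with $\Theta'(u,s)=u$ near a compact neighbourhood $\Omega$ of $\supp\Theta$, and put $Q=\Theta'_\hbar$. Then $\exp(i\theta\sN)\Theta_\hbar=e^{i\theta Q/\hbar}\Theta_\hbar$.

The set $\Sigma=\{(q,\eta)\in\Omega\}$ is invariant under the flow, since $q$ and $\eta$ Poisson commute. By Lemma \ref{lem:psido}, Proposition \ref{prop:flow} applies. This gives the estimate with the weight $\jp y^K$.

To insert $\jp x^K$, multiply on the left by $\Theta''_\hbar$, where $\Theta''=1$ on $\supp\Theta$. This does not change the function. By Lemma \ref{lem:psido}, the kernel of $\jp x^K\Theta_\hbar''$ is $O(\lambda^2\jp{\lambda(z-z')}^{-J})$ for every $J$.
\end{proof}

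\section{Spaces associated with the transport groups}\label{sec:spaces}

We call a block a choice of dyadic numbers $r_0\ge\lambda\ge1$ and $n_1,\dots,n_{d_1}\ge\frac12$ such that
\begin{equation}\label{eq:block}
r_0^\beta n_+^\gamma\sim\lambda,\qquad\text{where }n_+=\max_jn_j .
\end{equation}
Since $\beta+\gamma=1$, this forces $n_j\lesssim\lambda$. Given a block, we use the notation
$$
n_-=\min_jn_j,\qquad u_j=\frac{\nu_j}{n_j},\qquad s=\frac r{r_0},\qquad R_j=\Big(\frac{n_j}{r_0}\Big)^\beta,\qquad\rho=\frac\lambda{r_0}.
$$
The parabolic sectors of the joint spectrum are given by the multipliers
$$
S_c(\nu,r)=\prod_{j=1}^{d_1}\chi(n_j^{1/2}u_j/s-c_j)\,\psi(u_j)\,\tilde\psi(s),\qquad c\in\Z^{d_1}.
$$

\begin{Def}
For $K\ge0$ and $g=g(x,r)$, set
\begin{align*}
\|g\|_K&=\int_{\R^{d_1}}\prod_j\jp{x_j/R_j}^K\,\|g(x,\cdot)\|_{A_\rho^K}\,dx,\\
\|g\|_{\mathcal H^K}&=\sum_{c\in\Z^{d_1}}\sup_{\theta\in\R^{d_1}}\|\exp(i\theta\cdot\sN)S_c\,g\|_K .
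\end{align*}
\end{Def}

The seminorm $\|\cdot\|_{\mathcal H^K}$ plays the role of the adapted Hardy space norm of \cite{FP}. The Phillips calculus gives the following bound at once. Suppose that $M=\sum_cM_cS_c$, where
\begin{equation}\label{eq:measure}
M_c(\nu,r)=\int e^{i(\theta\cdot\nu-\tau r)}\,d\sigma_c(\theta,\tau),\qquad\int(1+|\tau|/\rho)^K\,d|\sigma_c|\le B
\end{equation}
for all $c$. Then
\begin{equation}\label{eq:phillips}
\|Mg\|_K\le B\,\|g\|_{\mathcal H^K}.
\end{equation}
The next result is the counterpart of the Sobolev embedding in \cite{FP}.

\begin{Prop}\label{prop:embed}
For every $K$, uniformly in the block and in $x^0\in\R^{d_1}$,
$$
\|\delta_{x^0}\|_{\mathcal H^K}\lesssim\prod_jn_j^{1/2}.
$$
\end{Prop}

\begin{proof}
The function $\exp(i\theta\cdot\sN)S_c\delta_{x^0}$ is a product of functions of $(x_j,r)$, and $A^K_\rho$ is an algebra. So it is enough to treat one factor, with $n=n_j$. Since $n\lesssim\lambda$, we may replace $\rho$ by $n/r_0$. The substitution $x\to R_jx$, $r\to r_0r/n$ then reduces us to the case $r_0=n$. In that case, the claim reads
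\begin{equation}\label{eq:plane}
\sum_{c\in\Z}\sup_\theta\big\|\jp x^K\jp y^K\exp(i\theta\sN)S_c(\sN,D_y)\delta_{(x^0,0)}\big\|_{L^1(\R^2)}\lesssim n^{1/2}.
\end{equation}
Only $c$ with $|c|\lesssim n^{1/2}$ occur. For bounded $n$, the estimate involves finitely many Schwartz eigenfunctions and is clear.

Let $n$ be large and $\hbar=1/n$. Choose $\Theta\in C_c^\infty((0,\infty)^2)$ equal to $1$ on $[\frac12,2]\times[\frac14,4]$, so that $S_c=S_c\Theta_\hbar$. By Lemmas \ref{lem:psido} and \ref{lem:packets}, $\Theta_\hbar\delta_{(x^0,0)}$ is a sum of $O(n^{1/2})$ packets of frequency $n$. It therefore suffices to show that, for each such packet $\varphi$, there is $\ell\in\R$ with
\begin{equation}\label{eq:decay}
\sup_\theta\big\|\jp x^K\jp y^K\exp(i\theta\sN)S_c\varphi\big\|_1\lesssim\jp{c-n^{1/2}\ell}^{-2}.
\end{equation}

As a function of $v=n^{1/2}u-cs$ and $s$, the multiplier $S_c$ is bounded in $C_c^\infty$. Fourier inversion in $(v,s)$ writes it as a superposition of the operators $\exp(i(\theta'\sN-\tau D_y))$, against a measure that integrates $\jp\tau^K$ with a uniform bound. Since $\exp(-i\tau D_y)$ is a translation, Corollary \ref{cor:group} shows that the left side of \eqref{eq:decay} is $O(1)$.

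Let $\varphi$ be a packet at $(z_0,\omega)$. If the line $\{z_0\}\times\R\omega$ meets the support of $\Theta(q,\eta)$, let $\ell$ be the value of $q/\eta$ on the intersection. This value is constant, by homogeneity. Otherwise, let $\ell=0$. In both cases $\ell=O(1)$, and $(q-\ell\eta)\Theta(q,\eta)$ vanishes on the line. By Lemmas \ref{lem:psido} and \ref{lem:packets}(i), the operator
$$
Y=n^{1/2}(\hbar\sN-\ell\hbar D_y)\Theta_\hbar
$$
preserves packets at $(z_0,\omega)$. If $c'=c-n^{1/2}\ell$ is large, then
$$
S_c\varphi=(c')^{-2}\,G_c\,Y^2\varphi,\qquad G_c=\Big(\frac{c'}{v+c's}\Big)^2S_c .
$$
The multiplier $G_c$ is again bounded in $C_c^\infty$ as a function of $(v,s)$. Applying the previous paragraph to $G_c$ and the packet $Y^2\varphi$ proves \eqref{eq:decay}.
\end{proof}

\section{The wave group}\label{sec:wave}

\begin{Theorem}\label{thm:dyadic}
For every $\epsilon>0$ and every dyadic $\lambda\ge1$,
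$$
\big\|\psi(\sqrt\cL/\lambda)\exp(i\sqrt\cL)\big\|_{L^1\to L^1}\lesssim_\epsilon\lambda^{\frac{d_*}2+\epsilon}.
$$
\end{Theorem}

By Theorem \ref{thm:RS}, we may assume that $\lambda$ is large. By translation invariance in $y$, it suffices to bound the $L^1$ norm of the kernel with source $(x^0,0)$, uniformly in $x^0$.

Let $\psi_0=1-\sum_{r_0\ge2}\psi(\cdot/r_0)$, the sum being over dyadic $r_0$. The frequencies $|\eta|\lesssim\lambda$ are covered by the classical theory.

\begin{Lemma}\label{lem:low}
The operator $\psi_0(|D_y|/\lambda)\psi(\sqrt\cL/\lambda)\exp(i\sqrt\cL)$ has norm $O(\lambda^{(d-1)/2})$ on $L^1$.
\end{Lemma}

\begin{proof}
Write $e^{i|\tau|}\psi(|\tau|/\lambda)=F^0(\tau)+F^\infty(\tau)$, with both functions even, $\supp\widehat{F^0}\subset[-3,3]$, and $F^\infty=O(\lambda^{-\infty})$ in $\mathcal S$. By finite propagation speed, $F^0(\sqrt\cL)\delta_{(x^0,0)}$ depends only on the values of $V$ in the ball $|x-x^0|\le4$. Using Theorem \ref{thm:RS} for $F^\infty$, we may thus modify $V$ outside this ball, at the cost of an error $O(\lambda^{-\infty})$ in $L^1$.

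If $|x^0|\le10$, replace $V$ by a fixed smooth $W$ that equals $V$ for $|x|\le14$, is positive for $x\neq0$, and is constant for large $|x|$. Choose a smooth $\varsigma(\eta)\ge0$ that vanishes for $|\eta|\le3$ and equals $|\eta|^2$ for $|\eta|\ge4$.

If $|x^0|>10$, discard the factor $\psi_0(|D_y|/\lambda)$, which is uniformly bounded on $L^1$. Rescale $y$ so that $V$ becomes $V/V(x^0)$. Then replace this function by some $W\sim1$ with uniformly bounded derivatives, and set $\varsigma=0$.

In both cases, let $\hbar=1/\lambda$ and let $P$ have the symbol $\mathsf p=|\xi|^2+W(x)|\eta|^2+\varsigma(\eta)$. Theorem \ref{thm:fc} applies to $P$. The operator to be estimated has the form $e^{iQ/\hbar}A'A$. Here $Q=f(P)$, with $f\in C_c^\infty$ real and $f(E)=\sqrt E$ on $[\frac1{32},32]$. The operators $A$ and $A'$ are localised in
$$
\Sigma=\{\tfrac1{16}\le\mathsf p\le16\},
$$
intersected with $\{|\eta|\le\frac52\}$ in the first case. The set $\Sigma$ is invariant under the flow. Near it, $f(\mathsf p)=(|\xi|^2+W|\eta|^2)^{1/2}$, which is homogeneous. Lemma \ref{lem:packets}(ii) and Proposition \ref{prop:flow} now write the kernel as a sum of $O(\lambda^{(d-1)/2})$ packets.
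\end{proof}

By \eqref{eq:Lambda}, the rest of the operator is the sum, over dyadic $r_0\geq2\lambda$ and $n_j\geq\frac12$, of the operators $M(\sN,|D_y|)$ with
$$
M(\nu,r)=e^{i\Lambda(\nu,r)}\,\psi(\Lambda(\nu,r)/\lambda)\,\psi(s)\prod_j\psi(u_j).
$$
Only blocks satisfying \eqref{eq:block} contribute, and there are $O((\log\lambda)^{d_1})$ of them. Fix one, and let $\mathcal K(x,y)$ be the corresponding kernel \eqref{eq:kernel}. Put
$$
\kappa=1\quad\text{if }m=1,\qquad\qquad\kappa=1+\frac\lambda{n_+n_-}\quad\text{if }m\ge2 .
$$
Note that $\kappa\lesssim\lambda$.

\begin{Lemma}\label{lem:sector}
For every $K$,
$$
\int\jp{y/\rho}^K\prod_j\jp{x_j/R_j}^K\,|\mathcal K(x,y)|\,dx\,dy\lesssim\kappa^{1/2}\lambda^{\frac{d-1}2}.
$$
\end{Lemma}

\begin{proof}
We have $M=\sum_cM_cS_c$ with
$$
M_c=e^{i\Lambda}\,\psi(\Lambda/\lambda)\,\psi(s)\prod_j\tilde\psi(u_j)\,\tilde\chi(n_j^{1/2}u_j/s-c_j).
$$
We claim that \eqref{eq:measure} holds for every $K$, with
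\begin{equation}\label{eq:B}
B\lesssim\kappa^{1/2}\prod_j(\lambda/n_j)^{1/2}.
\end{equation}
Given this, \eqref{eq:phillips} and Proposition \ref{prop:embed} yield $\|M\delta_{x^0}\|_{K+d_2}\lesssim\kappa^{1/2}\lambda^{d_1/2}$. Lemma \ref{lem:radial} then completes the proof.

To prove \eqref{eq:B}, let $\Lambda_0=r^\beta(\sum_j(\nu_j/b_0)^{2\gamma})^{1/2}$, which is homogeneous of degree one in $(\nu,r)$. Regard $\Lambda$ and $\Lambda_0$ as functions of $(u,s)\in(\frac14,4)^{d_1+1}$. By \eqref{eq:block}, both are comparable to $\lambda$, and all their derivatives are $O(\lambda)$.

If $m=1$, then $\Lambda=\Lambda_0$. In general, write $\Lambda-\Lambda_0=(\Lambda^2-\Lambda_0^2)/(\Lambda+\Lambda_0)$. By \eqref{eq:mu}, this function and all its derivatives are bounded by a constant times
$$
\frac{r_0^{2\beta}}\lambda\sum_jn_j^{2\gamma-2}\lesssim\lambda\Big(\frac{n_-}{n_+}\Big)^{2\gamma}n_-^{-2}\le\frac\lambda{n_+n_-},
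$$
since $1\le2\gamma<2$. So all derivatives of $\Lambda-\Lambda_0$ are $O(\kappa)$.

Split $M_c$ using the partition of unity
$$
\chi(\kappa^{1/2}s-i_0)\prod_j\chi(\lambda^{1/2}u_j/s-i_j),\qquad i\in\Z^{d_1+1}.
$$
The number of non-zero pieces is bounded by the right side of \eqref{eq:B}. Fix one piece and a point $(u^0,s^0)$ in its support. With $\ell=u^0/s^0$, use the affine coordinates
$$
v_0=\kappa^{1/2}(s-s^0),\qquad v_j=\lambda^{1/2}(u_j-\ell_js),\qquad v'=(v_1,\dots,v_{d_1}).
$$
The piece is supported in $|v|\lesssim1$, and all its cutoff factors have bounded derivatives in $v$.

By homogeneity, $\Lambda_0=s\Lambda_0(\ell+\lambda^{-1/2}v'/s,1)$. Taylor's formula shows that this is a linear function of $(u,s)$ plus $sE(v'/s)$, where $E$ is bounded together with all its derivatives. Next, the derivatives of $(u,s)$ with respect to $v$ are $O(\kappa^{-1/2})$. Hence $\Lambda-\Lambda_0$ differs from its first order Taylor polynomial at $(u^0,s^0)$ by a function with bounded derivatives in $v$.

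The piece therefore equals
$$
e^{i(\theta^0\cdot\nu-\tau^0r)}\,b(v),
$$
where $|\tau^0|\lesssim\lambda/r_0=\rho$ and $b$ is bounded in $C_c^\infty$. This is an element of the transport group times a bump function. In each $v_j$, including $v_0$, the coefficient of $r$ is $O(\lambda^{1/2}/r_0)=O(\rho)$. So Fourier inversion of $b$ represents the piece as in \eqref{eq:measure}, with weighted mass $O(1)$. Summing over the pieces gives \eqref{eq:B}.
\end{proof}

For small quantum numbers we use Plancherel's theorem instead, in the spirit of \cite{MSi,MM1}.

\begin{Lemma}\label{lem:volume}
For every $\epsilon>0$, $\|\mathcal K\|_1\lesssim\lambda^{\frac{d_2}2+\epsilon}\prod_jn_j^{1/2}$.
\end{Lemma}

\begin{proof}
Let $\delta=2\epsilon/d$, and consider the box $|x_j|\le\lambda^\delta R_j$, $|y|\le\lambda^\delta\rho$. By Lemma \ref{lem:sector} with $K$ large, the integral of $|\mathcal K|$ outside the box is $O(1)$. By Plancherel's theorem and Lemma \ref{lem:eigen}(i),
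$$
\|\mathcal K\|_2^2\lesssim r_0^{d_2}\prod_jr_0^\beta n_j^\gamma=r_0^{d_2}\prod_j\frac{n_j}{R_j}.
$$
Apply the Cauchy--Schwarz inequality on the box, and recall that $r_0\rho=\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dyadic}]
By Lemma \ref{lem:low} and the count of blocks, it suffices to show that $\|\mathcal K\|_1\lesssim\lambda^{d_*/2+\epsilon}$ for each block. For $m=1$ this is Lemma \ref{lem:sector}.

Let $m\ge2$ and $d_1\ge2$. If $n_+n_-\ge\lambda$, then $\kappa\le2$ and Lemma \ref{lem:sector} applies. Otherwise $\prod_jn_j\lesssim\lambda^{d_1-1}$, and Lemma \ref{lem:volume} gives the bound $\lambda^{(d-1)/2+\epsilon}$.

Let $m\ge2$ and $d_1=1$, and write $n=n_1$. The two lemmas together give
$$
\|\mathcal K\|_1\lesssim\lambda^{\frac{d-1}2+\epsilon}\min\big(1+\lambda^{1/2}n^{-1},\,n^{1/2}\big)\lesssim\lambda^{\frac{d-1}2+\frac16+\epsilon},
$$
the worst case being $n\sim\lambda^{1/3}$. Finally, $\frac{d-1}2+\frac16=\frac{d_*}2$.
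\end{proof}

We can now prove the main estimate.

\begin{Theorem}\label{thm:main}
Let $1\le p\le\infty$ and $\alpha>s_p$, with $s_p$ as in \eqref{eq:sp}. Then
$$
\sup_{t\in\R}\big\|(I+t^2\cL)^{-\alpha/2}\exp(it\sqrt\cL)\big\|_{L^p\to L^p}<\infty .
$$
\end{Theorem}

\begin{proof}
By dilation and complex conjugation, we may take $t=1$. Interpolation with $L^2$ and duality turn Theorem \ref{thm:dyadic} into the bound $O(\lambda^{s_p+\epsilon})$ on $L^p$. By Theorem \ref{thm:RS}, the operator $(I+\cL)^{-\alpha/2}\tilde\psi(\sqrt\cL/\lambda)$ has norm $O(\lambda^{-\alpha})$. So the dyadic pieces with $\lambda\ge2$ can be summed.

It remains to treat the multiplier $\jp\tau^{-\alpha}\psi_0(\tau)e^{i\tau}$, $\tau\geq0$. Theorem \ref{thm:RS} applies to $\jp\tau^{-\alpha}\psi_0(\tau)$. It also bounds the dyadic pieces of $\jp\tau^{-\alpha}\psi_0(\tau)(e^{i\tau}-1)$ at scale $\lambda\le1$ by $O(\lambda)$, and these bounds are summable.
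\end{proof}

\begin{Cor}\label{cor:mult}
(i) If $s_p<1$, then $\sin(t\sqrt\cL)/(t\sqrt\cL)$ is bounded on $L^p$, uniformly in $t\neq0$. For the Grushin operator, this is the range $|\frac1p-\frac12|<\frac1{d-1}$.

(ii) Let $d_1\ge2$ and $\sigma>d/2$. If $\supp F\subset[\frac12,2]$, then
$$
\sup_{t>0}\|F(t\sqrt\cL)\|_{L^1\to L^1}\lesssim\|F\|_{H^\sigma(\R)}.
$$
In particular, the Bochner--Riesz means $(I-t\cL)_+^\delta$ are uniformly bounded on $L^1$ for $\delta>\frac{d-1}2$.
\end{Cor}

\begin{proof}
Part (i) follows from the same dyadic summation.

For (ii), we use the standard subordination to the wave group; see \cite{MMN}. By Theorems \ref{thm:main} and \ref{thm:RS}, the operator $\exp(it\sqrt\cL)\tilde\psi(\sqrt\cL)$ has norm $O(\jp t^\alpha)$ on $L^1$ for every $\alpha>\frac{d-1}2$. Fourier inversion gives
$$
\|F(\sqrt\cL)\|_{L^1\to L^1}\lesssim\int|\hat F(t)|\jp t^\alpha\,dt\lesssim\|F\|_{H^\sigma}
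$$
when $\alpha<\sigma-\frac12$. The Bochner--Riesz multiplier is the sum of a smooth function and a function supported in $[\frac12,2]$ that lies in $H^\sigma$ for all $\sigma<\delta+\frac12$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

\begin{Theorem}\label{thm:lower}
Let $1\le p\le\infty$ and $t\ne0$. If $(I+t^2\cL)^{-\alpha/2}\exp(it\sqrt\cL)$ is bounded on $L^p(\R^d)$, then $\alpha\ge s_p$.
\end{Theorem}

The Euclidean lower bound is known \cite{MMN}. The new case is $d_1=1$, $m\ge2$. There we follow a point source of frequency $n$ up to times of order $n^2$.

Fix $\psi_1\in C_c^\infty((1-\delta,1+\delta))$ equal to $1$ near $1$, with $\delta$ small, and set
$$
f=\psi_1(\sqrt\cL/n)\,\psi_1(|D_y|/n)\,\delta_{(0,0)},\qquad U(t,\cdot)=\exp(it\sqrt\cL)f .
$$
Let $T=n^2$ and $I_0=\{x\in\R:x^{2m}\le\frac23\}$. We equip $X=[T,2T]\times I_0\times\R^{d_2}$ with the measure $T^{-1}dt\,dx\,dy$.

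\begin{Lemma}\label{lem:spread}
Let $d_1=1$ and $m\ge2$. For large $n$,
$$
\|U\|_{L^2(X)}^2\gtrsim n^d,\qquad\|U\|_{L^4(X)}^4\lesssim n^2\log n .
$$
\end{Lemma}

\begin{proof}
Up to a constant factor,
$$
U(t,x,y)=\sum_k\int e^{i(y\cdot\eta+tE_k^{1/2}|\eta|^\beta)}c_k(x,\eta)\,d\eta,
$$
where
$$
c_k(x,\eta)=\psi_1(E_k^{1/2}|\eta|^\beta/n)\,\psi_1(|\eta|/n)\,|\eta|^\beta\phi_k(|\eta|^\beta x)\phi_k(0).
$$
Only even $k\sim n$ contribute. For these, $E_k^{1/2}\sim n^\gamma$ and $E_k^{1/(2m)}\sim n^\beta$.

On the support of the cutoffs, $(|\eta|^\beta x)^{2m}/E_k=(1+O(\delta))x^{2m}$. So the interval $|\eta|^\beta I_0$ contains $\{z:z^{2m}\le\frac12E_k\}$ and is contained in $\{z:z^{2m}\le\frac34E_k\}$. Lemma \ref{lem:eigen}(ii) then shows that, for $x\in I_0$, the function $c_k$ and all its derivatives in $\eta$ are $O(1)$. It also shows that $\int_{I_0}|c_k|^2\,dx\gtrsim1$ wherever both cutoffs equal $1$.

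For the $L^2$ bound, use Plancherel's theorem in $y$, and integrate in $t$ against a smooth non-negative bump function supported in $[T,2T]$. For fixed $\eta$, the frequencies $E_k^{1/2}|\eta|^\beta$ are separated by a positive constant, by \eqref{eq:mu}. The off-diagonal terms therefore contribute $O(n^{-\infty})$. The diagonal terms contribute at least a constant times $n\cdot n^{d_2}=n^d$.

For the $L^4$ bound, write $y=tv$ and substitute $\eta=n\eta'$. Each integral then has the large parameter $tn\sim n^3$, while each derivative of the amplitude costs a factor $n$. Unless $|v|\sim1$, integration by parts shows that the integral is $O((n\jp v)^{-J})$ for every $J$.

For $|v|\sim1$, the function $v\cdot\eta+E_k^{1/2}|\eta|^\beta$ has exactly one critical point. It is non-degenerate because $0<\beta<1$, and it satisfies $|\eta|=(\beta E_k^{1/2}/|v|)^{1/\gamma}$. The critical value is
$$
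g(v)\mu_k,\qquad g(v)=\gamma(\beta/|v|)^{\beta/\gamma}\sim1 .
$$
Apply stationary phase \cite[Theorem 7.7.5]{Ho}. Each successive term gains a factor $n^2/(tn)\sim n^{-1}$. Summing over the $O(n)$ values of $k$, we obtain
\begin{equation}\label{eq:stat}
U(t,x,tv)=(n/t)^{d_2/2}\Big(\sum_{k\sim n}A_k(x,v)e^{itg(v)\mu_k}+O(1)\Big),
\end{equation}
where the coefficients $A_k$ are bounded and do not depend on $t$.

We now count frequencies, as usual for fourth moments of exponential sums. Majorise the indicator function of $[1,2]$ by a non-negative Schwartz function with compactly supported Fourier transform. This bounds the mean over $[T,2T]$ of the fourth power of the modulus of the sum in \eqref{eq:stat} by a constant times the number of quadruples $k_i\sim n$ with
$$
|\mu_{k_1}+\mu_{k_2}-\mu_{k_3}-\mu_{k_4}|\lesssim n^{-2}.
$$
By \eqref{eq:mu}, this condition first forces $k_1+k_2=k_3+k_4$. Write $\nu_i=k_i+\frac12$. Since $b_1\ne0$, it then forces
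$$
\frac{(\nu_1+\nu_2)\,|(k_3-k_1)(k_3-k_2)|}{\nu_1\nu_2\nu_3\nu_4}=\Big|\frac1{\nu_1}+\frac1{\nu_2}-\frac1{\nu_3}-\frac1{\nu_4}\Big|\lesssim n^{-2}.
$$
Thus $|(k_3-k_1)(k_3-k_2)|\lesssim n$. There are $O(n^2\log n)$ such quadruples. Since $dy=t^{d_2}dv$ and $(n/t)^{2d_2}t^{d_2}\sim1$, the $L^4$ bound follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
The case $p=2$ follows from the spectral theorem. By duality, assume $1\le p<2$. Negative powers of $I+t^2\cL$ are bounded on $L^p$, so we may assume $\alpha\ge0$. By dilation and complex conjugation, the assumed bound holds uniformly in $t>0$.

We first recall the transplantation argument of \cite{KST}. Magnify isotropically by the factor $1/t$ around a point where $V=1$. As $t\to0$, the operator $t^2\cL$ converges to the Euclidean $-\Delta$ in the strong resolvent sense. The $L^p$ bound passes to the limit. By \cite{Peral,Miyachi}, it follows that $\alpha\ge(d-1)(\frac1p-\frac12)$.

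Now let $d_1=1$ and $m\ge2$. Theorem \ref{thm:RS} gives $\|f\|_1\lesssim1$, and Lemma \ref{lem:eigen}(i) gives $\|f\|_2\lesssim n^{d/2}$. Hence $\|f\|_p\lesssim n^{d(1-1/p)}$. By Theorem \ref{thm:RS} again, $(I+t^2\cL)^{\alpha/2}\tilde\psi(\sqrt\cL/n)$ has norm $O(n^{3\alpha})$ on $L^p$ for $t\in[T,2T]$. The assumption therefore implies
$$
\|U\|_{L^p(X)}\lesssim n^{3\alpha+d(1-1/p)}.
$$
On the other hand, H\"older's inequality and Lemma \ref{lem:spread} give
$$
\|U\|_{L^p(X)}\ge\|U\|_{L^2(X)}\Big(\frac{\|U\|_{L^2(X)}^4}{\|U\|_{L^4(X)}^4}\Big)^{\frac1p-\frac12}\gtrsim n^{d/2}\Big(\frac{n^{2d-2}}{\log n}\Big)^{\frac1p-\frac12}.
$$
Letting $n\to\infty$, we conclude that $3\alpha\ge(3d-2)(\frac1p-\frac12)$, that is, $\alpha\ge s_p$.
\end{proof}

\end{document}
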